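\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\ZM{\mathbb{Z}}\def\QM{\mathbb{Q}}\def\FM{\mathbb{F}}
\def\OC{\mathcal{O}}\def\BC{\mathcal{B}}\def\WC{\mathcal{W}}\def\HC{\mathcal{H}}
\def\SC{\mathcal{S}}\def\PC{\mathcal{P}}\def\IC{\mathcal{I}}\def\KC{\mathcal{K}}
\def\bG{\mathbf{G}}\def\bm{\mathbf{m}}\def\bl{\mathbf{l}}
\def\pG{\mathfrak{p}}\def\aG{\mathfrak{a}}\def\nG{\mathfrak{n}}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\Fr{\mathrm{Fr}}\def\ch{\mathrm{ch}}
\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Picent}{Picent}
\DeclareMathOperator{\Wh}{Wh}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\New}{New}
\DeclareMathOperator{\ord}{ord}
\def\simto{\xrightarrow{\ \sim\ }}

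\makeatletter
\renewcommand{\subsubsection}{\@startsection{subsubsection}{3}{\parindent}{-\baselineskip}{-0.01\baselineskip}{\bfseries}}
\makeatother
\def\alin#1{\subsubsection{\mdseries\itshape #1}. --- }
\newtheorem*{thm}{Theorem}
\newtheorem*{lem}{Lemma}
\newtheorem*{pro}{Proposition}

\title{A converse to the functoriality principle for blocks of $p$-adic linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dat has shown that a morphism of $L$-groups of $\GL$-type which identifies two centralizers gives an equivalence between two blocks of $\overline\QM_\ell$-representations. We describe all equivalences between blocks of such groups, with coefficients in $\overline\ZM_\ell$ as well as in $\overline\QM_\ell$. Those that preserve the Whittaker functor correspond bijectively to the isomorphisms of Bernstein centres that respect the reducibility locus. From this we deduce a classification of $\overline\ZM_\ell$-blocks up to equivalence, and we replace the condition on centralizers by a weaker one that is necessary and sufficient.
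\end{abstract}

\tableofcontents

\section{Main statements}

Throughout, $F$ is a finite extension of $\QM_p$ and $\ell\neq p$ is a prime. We write $k=\overline\QM_\ell$, $\OC=\overline\ZM_\ell$ and $\FM=\overline\FM_\ell$, and $R$ stands for either $k$ or $\OC$. All groups $\bG$ are of $\GL$-type, that is, products of Weil restrictions of general linear groups, and $G=\bG(F)$. Functors are $R$-linear and are counted up to isomorphism.

The main theorem of \cite{Dat} attaches an equivalence of $k$-blocks to any morphism of $L$-groups that induces an isomorphism on the centralizer of an inertial parameter. The same paper conjectures an analogue over $\OC$. It leaves open which transfers come from equivalences, and which other equivalences exist. We answer both questions, for both coefficient rings.

\subsection{The exact range of functoriality}

\alin{Blocks and their types}\label{types}
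Let $K_F$ be the inertia group $I_F$ if $R=k$, and its prime-to-$\ell$ part $I_F^{(\ell)}$ if $R=\OC$. Put $\Gamma=W_F/K_F$. The blocks $\Rep_\phi(G)$ of the category of smooth $R$-representations of $G$ are indexed by the classes of admissible parameters $\phi:K_F\to{}^L\bG$, see \cite[1.1.1, 1.2.1]{Dat}. We denote by $\Irr_\phi(G)$ the set of irreducible $k$-representations in the block. The centralizer $C=C_{\hat\bG}(\phi)$ is dual to a group
$$\bG_\phi=\prod_{i\in I}\Res_{F_i|F}\GL_{n_i},\qquad K_F\subset W_{F_i}.$$
Let $q_i$ be the size of the residue field of $F_i$. We call $(n_i,q_i)_{i\in I}$ the \emph{type} of the block, and we put $I^+=\{i: n_i\geq2\}$. The objects attached to a second block carry a prime.

Let $\Wh$ be the functor of coinvariants with respect to a generic character $\vartheta$ of a maximal unipotent subgroup $U$ of $G$. An equivalence of blocks $\Phi$ is \emph{normalized} if $\Wh\circ\Phi\simeq\Wh$. If $Z$ is the centre of a block, each invertible $Z$-module $\aG$ gives an autoequivalence $\aG\otimes_Z-$, which we call a \emph{twist}. There is no non-trivial twist when $R=k$, since $Z$ is then factorial.

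\alin{A necessary and sufficient condition}\label{criterion}
Let $\xi:{}^L\bG'\to{}^L\bG$ be any morphism of $L$-groups, let $\phi'$ be an admissible $K_F$-parameter of $\bG'$, and put $\phi=\xi\circ\phi'$. If $R=\OC$ we assume, as in \cite[1.2.2]{Dat}, that $\xi(W_F)$ has bounded projection to $\hat\bG(k)$.

\begin{thm}
The following are equivalent.
\begin{enumerate}
\item[(a)] The transfer $\xi_*:\Irr_{\phi'}(G')\to\Irr_\phi(G)$ is induced by an equivalence of categories $\Rep_{\phi'}(G')\simto\Rep_\phi(G)$.
\item[(b)] The transfer $\xi_*$ is bijective.
\item[(c)] The map $H^1(\Gamma,C'_{\rm ab})\to H^1(\Gamma,C_{\rm ab})$ is bijective, and one can identify $I'^+$ with $I^+$ and conjugate the $F_i'$ so that:
\begin{itemize}
\item $n_i=n_i'$ and $F_i'\subset F_i$ for $i\in I^+$, and up to automorphisms of the simple factors, $C'_{\rm der}\to C_{\rm der}$ is the product of the diagonal maps $\SL_{n_i}^{W_F/W_{F_i'}}\to\SL_{n_i}^{W_F/W_{F_i}}$;
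\item if $i\in I^+$ and $F_i\neq F_i'$, then $F_i|F_i'$ is totally ramified and $\ell\nmid|\GL_{n_i}(\FM_{q_i})|$.
\end{itemize}
\end{enumerate}
When these conditions hold, exactly one equivalence as in (a) is normalized, and the others are its twists.
\end{thm}

For $R=k$ all the $F_i$ are unramified. Condition (c) then says that $\xi$ is an isomorphism on the derived groups of the centralizers, and on the Frobenius coinvariants of their abelianizations. The special case where $C'\to C$ is an isomorphism is Theorem 1.1.2 of \cite{Dat} for $R=k$, and Conjecture 1.2.2 of \cite{Dat} for $R=\OC$.

\alin{Examples}
In both examples $\phi'$ is trivial and the centralizers have different dimensions.

i) Let $F'|F$ be unramified quadratic and let $\xi$ be dual to $F^\times\subset F'^\times$. The conditions hold over $k$. They hold over $\OC$ exactly when $\ell\nmid q_F+1$.

ii) Let $R=\OC$ and let $\xi$ be base change for $\GL_n$ along a totally ramified extension of degree divisible by $\ell$. An example where (a) fails is given in \cite[1.2.2]{Dat}. By the theorem, (a) holds exactly when $\ell\nmid|\GL_n(\FM_{q_F})|$.

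\subsection{All equivalences between blocks}

In this subsection $\BC$ and $\BC'$ are arbitrary $R$-blocks. Their base fields may differ, even in residue characteristic.

\alin{Reconstruction from the centre}\label{torelli}
Let $X$ be the variety of $k$-points of the centre $Z$ of $\BC$. The \emph{reducibility locus} $D\subset X$ is the set of points over which there is more than one irreducible $k$-representation. An isomorphism $f:X\to X'$ is \emph{admissible} if $f^*Z'=Z$ and $f(D)=D'$. Clearly any equivalence $\BC\simto\BC'$ induces an admissible isomorphism. Let $\Picent(\BC)$ be the group of autoequivalences that induce the identity of $Z$, and put $[n]_q!=\prod_{j=1}^n\frac{q^j-1}{q-1}$.

\begin{thm}
i) Every admissible isomorphism $f$ is induced by a unique normalized equivalence $\Phi_f:\BC\simto\BC'$.

ii) Let $J=\{i\in I^+:[n_i]_{q_i}!\in R^\times\}$. There is an exact sequence
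$$1\to\Pic(Z)\to\Picent(\BC)\to(\ZM/2\ZM)^J\to1.$$
\end{thm}

So every equivalence is uniquely the composite of some $\Phi_f$ with an element of $\Picent(\BC)$. The admissible isomorphisms over $k$ are listed in Proposition \ref{isok}. They are composed of isomorphisms $\prod\GL_{n_i}\simto\prod\GL_{n_i'}$, multiplications by unramified characters, and one exceptional map for each factor with $n_i=2$. Over $\OC$, apart from the exceptional maps, they are given on each component of $X$ by the monomial formula \eqref{monomial}.

\alin{Classification of blocks}\label{classif}
Let $v_\ell$ be the $\ell$-adic valuation. Define the \emph{invariant} of a pair $(n,q)$ by the table
$$\begin{array}{c|ccc}
 & n=1 & n=2 & n\geq3\\ \hline
R=k & (1) & (2) & (n,q)\\
R=\OC & (1,v_\ell(q-1)) & (2,v_\ell(q-1),v_\ell(q+1)) & (n,q)
\end{array}$$

\begin{thm}
Two $R$-blocks are equivalent if and only if their types have the same multiset of invariants. This is also the condition for their derived categories to be equivalent.
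\end{thm}

In particular, for $n\geq3$ the category of smooth representations of $\GL_n(F)$ determines $q_F$. This contradicts the claim of the preprint \cite{Repaka} that the category does not depend on $F$.

\subsection{Context and method}

\alin{Earlier work}
Over $k$, the equivalences of \cite{Dat} come from the Hecke algebra computations of Bushnell and Kutzko \cite{BK}, and we use them. The independence of $q$ for $n=2$ is known over $k$, see \cite{Kar}. The dependence on $q$ of affine Hecke algebras of type $A$ is studied up to isomorphism in \cite{Yan,Iso}, and up to Morita equivalence for $\SL_3$ in \cite[Thm 9.2]{ABPS}. With integral or modular coefficients, equivalences were constructed by Dat \cite{Dattame} between tame blocks, and by Chinello \cite{Chi} and Dat--Fintzen \cite{DF} for reduction to depth zero. These last three works construct particular equivalences and leave open their compatibility with the Langlands correspondence.

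\alin{On the proofs}
We first realize a block as an algebra of operators on the centres of its Levi subgroups (\S\ref{secop}). This is in the spirit of Soergel's structure theorem, and over $k$ it is a variant of the residue construction of \cite{GKV}. The use of hereditary orders in codimension one follows \cite{SV} and Fr\"ohlich's theory of Picard groups \cite[\S37]{Reiner}.

The main point is that an abstract admissible isomorphism extends to the centres of all Levi subgroups. Over $k$ we recover the torus that covers $X$ from a canonical volume form on $X\setminus D$ (\S\ref{seciso}). This uses the idea of the skeleton of a volume form \cite{KS}, together with the type $A$ case of Opdam's inequality on residual cosets \cite{Opdam}. See \cite{LZ} for the analogous problem for the usual discriminant. Over $\OC$, congruences then force the different components of $X$ to be transformed compatibly (\S\ref{seclift}). Here the description of $Z$ by Helm and Moss \cite{HM} is essential.

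We do not classify $\FM$-blocks, and we say nothing about groups that are not of $\GL$-type.

\section{Details and proofs}

\emph{Notation.} We fix a block $\BC=\Rep_\phi(G)$. The group $\Gamma_i=W_{F_i}/K_F$ is $\ZM$ if $R=k$ and $\ZM_\ell\rtimes\ZM$ if $R=\OC$. In it we choose a geometric Frobenius $\Fr$ and a generator $t$ of inertia. An index $k$ means that $\ell$ has been inverted.

\subsection{Recollections}

\alin{Parameters}\label{param}
By \cite[2.3.5, 2.4.6, 2.4.7]{Dat}, ${}^L\bG_\phi$ identifies with the subgroup $C\cdot\varphi(W_F)$ of ${}^L\bG$, where $\varphi$ is any extension of $\phi$. This identifies $\Irr_\phi(G)$ with the set $\PC$ of families $(\rho_i,N_i)_{i\in I}$ of classes of Frobenius-semisimple Weil--Deligne representations of $\Gamma_i$ of dimension $n_i$. On each linear factor of $G$, the Langlands parameter is a sum of terms $\mathrm{Ind}(\tilde\sigma_i\otimes(\rho_i,N_i))$. The $\tilde\sigma_i$ are fixed, and we take them with finite image. We are free to multiply them by characters of $\Gamma_i$ of finite order. The variety $X$ is the set of families $(\rho_i)$.

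An irreducible representation of $\Gamma_i$ is determined by the set $o$ of eigenvalues of $t$, which is an orbit of $\ell$-power roots of unity under $\zeta\mapsto\zeta^{q_i}$, and by the scalar $z$ by which $\Fr^{d}$ acts, where $d=|o|$ is the dimension. We call $(i,o)$ its \emph{label}. If $R=k$, then $o=\{1\}$.

A connected component $X_\psi$ of $X$ is obtained by fixing the labels of the irreducible summands. Index these summands by a set $\SC_\psi=\bigsqcup_i\SC_i$, and denote their dimensions by $d_a$. Then $X_\psi=T_\psi/W_\psi$, where $T_\psi$ is the torus with coordinates $(z_a)_{a\in\SC_\psi}$ and $W_\psi$ is the group of permutations that preserve labels. The component $X_\psi$ is the variety of a $k$-block. In the type of this $k$-block, a label $(i,o)$ of multiplicity $m$ contributes the pair $(m,q_i^{|o|})$. The set $D\cap X_\psi$ is the locus where $z_a=q_i^{d_a}z_b$ for some $a,b$ with the same label $(i,o)$.

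The \emph{main component} $X_1=T/W$ is the one where $t$ acts trivially. On it we write $x_{i,a}$ for the coordinates and $e_{i,j}$ for their elementary symmetric functions. The set $D\cap X_1$ has one irreducible component $D_i$ for each $i\in I^+$.

\alin{Known results}\label{facts}
We use the following facts.

\smallskip
(F1) \emph{We have $Z_k=k[X]$, and $Z$ is the $R$-algebra of functions on $X$ generated by the coefficients of the characteristic polynomials of the $\rho_i(w)$, $w\in\Gamma_i$. The elements $w$ of non-zero degree suffice.}

For $R=k$ this is Bernstein's description. For $R=\OC$, the main theorem of \cite{HM} (the strong conjecture of \cite{Curtis}) says that $Z$ is the tensor product over $i$ of the rings of $\GL_{n_i}$-invariant functions on the connected component of $(1,1)$ in the scheme of pairs of invertible matrices $(\Fr,t)$ satisfying the tame relation. By \cite[Thm VIII.3.6]{FS}, these invariants lift to $\GL_{n_i}^2$. By \cite{Donkin}, they are therefore generated by inverses of determinants and by the coefficients of the characteristic polynomials of positive words in $\Fr$ and $\Fr\, t$. Finally, $Z$ is reduced and torsion free \cite{Helm}.

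\smallskip
(F2) \emph{The functor $\Wh$ on $\BC$ is represented by a finitely generated projective object $\WC$, and $\End(\WC)=Z$. For a standard Levi subgroup $M$, normalized induction satisfies $\Wh\circ\, i_M^G\simeq\Wh$} \cite[\S3, \S5]{Whit}.

The references for (F1) and (F2) work over $W(\FM)$. The statements pass to $\OC$ by flat base change to the integers of $\mathbb{C}_\ell$ and descent, except for the last isomorphism, which comes from the Bruhat filtration over any of these rings.

\smallskip
(F3) \emph{The functor $i_M^G$ is left adjoint to the Jacquet functor $\bar r_M$ along the opposite parabolic subgroup} \cite{Finitude}. \emph{Irreducible cuspidal representations over $k$ or $\FM$ are generic} \cite[Ch.~III]{Vigbook}.

\smallskip
(F4) \emph{If $R=k$, then $\BC$ is equivalent to the principal block of $G_\phi$, compatibly with the parametrization by $\PC$, and hence to the category of modules over the Iwahori--Hecke algebra $\bigotimes_i\HC(n_i,q_i)$. The resulting parametrization of simple modules depends only on the type} \cite[1.1.4, 2.4.9]{Dat}. \emph{This algebra is finite and free over its centre, and its global dimension is $\dim X$} \cite{OS}.

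\subsection{A block as an algebra of operators}\label{secop}

\alin{Projective generators}\label{gen}
Let $\bm=(n_{i,h})_{i\in I,\,1\leq h\leq r}$ be an array of non-negative integers, with no zero column, such that $\sum_hn_{i,h}=n_i$. It defines a standard Levi subgroup $M$ and a block of $M$. The variety $X_\bm$ of this block consists of families $(\rho_{i,h})$ of semisimple representations of $\Gamma_i$ of dimensions $n_{i,h}$. It maps to $X$ by direct sum. Every block of a standard Levi subgroup that induces into $\BC$ arises in this way.

Let $Z_\bm$ and $\WC_\bm$ be the centre and the object of (F2) for this block, and put $P_\bm=i_M^G\WC_\bm$. By (F2) and (F3), $P_\bm$ is finitely generated and projective, and $\Wh(P_\bm)=Z_\bm$. The $P_\bm$ generate $\BC$, because every simple object has a non-zero cuspidal Jacquet module.

A point of $X_\bm$ above $X_\psi$ is the $W_\psi$-orbit of a pair $(z,h)$, where $z\in T_\psi$ and the function $h$ on $\SC_\psi$ records the column in which each summand is placed. Let $D_\bm\subset X_\bm$ be the hypersurface where
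$$z_a=q_i^{d_a}z_b\quad\text{for some $a,b$ with the same label $(i,o)$ and with } h(a)\leq h(b).$$
Let $Z_\bm^\circ\subset k[X_\bm]$ be its ideal.

\alin{Detecting integrality}\label{satur}
The next lemma reduces questions over $\OC$ to questions over $k$.

\begin{lem}
Let $P,Q$ be finitely generated projective $\OC$-representations of $G$. A map $u:P_k\to Q_k$ sends $P$ into $Q$ if and only if $\Wh(u)$ sends $\Wh(P)$ into $\Wh(Q)$.
\end{lem}
\begin{proof}
Suppose the second condition holds. The image $V$ of $P$ in $Q_k/Q$ satisfies $\Wh(V)=0$, and it embeds in $C_c^\infty(G,(k/\OC)^r)$ for some $r$. Hence each $\beta\in V$ satisfies $\int_U\beta(gug')\vartheta(u)^{-1}du=0$ for all $g,g'\in G$. We show that $\beta=0$.

Treating one factor at a time, assume $G=\GL_N(E)$, with $U$ and $\vartheta$ standard. Let $U_j\subset U$ be the subgroup supported on the last $j$ columns, and let $B_j(g,g')$ be the same integral over $U_j$. We have $U_j=V_j\ltimes U_{j-1}$ with $V_j\simeq E^{N-j}$. The upper left subgroup $\GL_{N-j}(E)$ normalizes $U_{j-1}$, fixes $\vartheta|_{U_{j-1}}$, and is transitive on the non-trivial characters of $V_j$.

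So if $B_j=0$ identically, the Fourier transform of $y\mapsto B_{j-1}(gy,g')$ on $V_j$ vanishes away from the origin. It is locally constant, so it vanishes everywhere. Since $p\in\OC^\times$, Fourier inversion gives $B_{j-1}=0$. By descending induction $B_0=0$, that is, $\beta=0$.
\end{proof}

\alin{Morphisms between the generators}\label{homs}
We can now describe $\BC$ in terms of commutative algebra.

\begin{pro}
The functor $\Wh$ induces a bijection
$$\Hom_G(P_\bm,P_\bl)\simto\{u\in\Hom_Z(Z_\bm,Z_\bl): u_k(Z_\bm^\circ)\subset Z_\bl^\circ\}.$$
\end{pro}
\begin{proof}
Over $\OC$, the object $(P_\bm)_k$ is a sum of objects of the same kind for the $k$-blocks, one for each component of $X_\bm$. By Lemma \ref{satur} we may therefore assume $R=k$.

Put $A=\End(\bigoplus P_\bm)$, $L=\bigoplus Z_\bm$ and $L^\circ=\bigoplus Z_\bm^\circ$. By (F4), $A$ is a finite projective $Z$-module, of global dimension $d=\dim X$. In particular $A=\bigcap A_\pG$, where $\pG$ runs over the primes of height one of $Z$.

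Above a point $x\notin D$ there is a single irreducible representation, and it is generic. So $\WC$ becomes a progenerator after localization at $x$, and $A_x=\End_{Z_x}(L_x)$. Thus $A$ is an order in $\End_\KC(L\otimes\KC)$, where $\KC=\mathrm{Frac}(Z)$. It remains to show that $A$ preserves $L^\circ$, and that $A_\pG$ is the stabilizer of $L_\pG$ and $L_\pG^\circ$ when $\pG$ is the ideal of some $D_i$.

\emph{$A$ preserves $L^\circ$.} Let $D^\circ\subset D$ be the dense open set where the $x_{i,a}$ are distinct for each $i$ and exactly one equation $x_{i,a}=q_ix_{i,b}$ holds. Above $x\in D^\circ$ there are two irreducible representations. Exactly one of them, $\pi_x$, is generic. It is induced from the product of some cuspidal representations and of the generalized Steinberg quotient of $\tau\times\tau|\det|$, where $\tau$ corresponds to $a$ and $\tau|\det|$ to $b$.

The map $X_\bm\to X$ is \'etale above $x$. So $\Hom(P_\bm,\pi_x)=\Hom(\WC_\bm,\bar r_M\pi_x)$ is a sum of $Z_\bm$-eigenspaces, indexed by the points $y$ above $x$. By the geometric lemma, the eigenspace of $y$ is non-zero exactly when $h(a)\leq h(b)$, that is, when $y\in D_\bm$. A non-zero map $g$ in it is surjective, so $\Wh(g):Z_\bm\to k$ is a non-zero multiple of evaluation at $y$. Hence $Z_\bm^\circ$ is the intersection of the kernels of $\Wh(g)$ over all $x\in D^\circ$ and all $g:P_\bm\to\pi_x$. This description is functorial in $P_\bm$.

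\emph{$A_\pG$ is hereditary.} Write a simple $A_\pG$-module as $S_\pG$, with $S$ a finite $A/\pG A$-module. Choose a closed point $x\in D_i$ at which $Z/\pG$ is regular and $S$ is free over $Z/\pG$. Then $Z_x$ contains an $S_x$-regular sequence of length $d-1$. By Nakayama's lemma, dividing by it raises the projective dimension by $d-1$. So $S_x$, and hence $S_\pG$, has projective dimension at most $1$.

By \cite[\S39]{Reiner}, the $A_\pG$-lattices in $L\otimes\KC$ form a chain $(L_j)_{j\in\ZM}$ with $L_0=L_\pG$ and $L_{j+e}=\pG L_j$, and $A_\pG$ is the stabilizer of this chain. The semisimple quotient of $A_\pG$ is a product of $e$ matrix algebras over the residue field of $\pG$. Spreading out, $A$ has $e$ simple modules above a general point of $D_i$. So $e=2$. Finally $\pG L_\pG\subsetneq L_\pG^\circ\subsetneq L_\pG$, as one sees on an array with $X_\bm=T$. Hence $L_1=L_\pG^\circ$.
\end{proof}

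\alin{Liftable isomorphisms}\label{liftable}
By the proposition, $P_\bm$ depends only on the compositions of the $n_i$ obtained by deleting the zeros from the rows of $\bm$. From now on we keep one $\bm$ for each family of compositions, and we define $A$, $L$ and $L^\circ$ accordingly, over $R$. Each of $Z$, $L$ and $L^\circ$ is then a tensor product over $i$ of an object that depends only on $(n_i,q_i)$. So they make sense for any type, even if the $q_i$ are powers of different primes.

We call an admissible isomorphism $f$ \emph{liftable} if there is an $f^*$-semilinear bijection $L'\to L$ that takes $L'^\circ$ onto $L^\circ$. Composites, inverses and products of liftable isomorphisms are liftable. By the proposition, such a bijection gives an isomorphism $A'\simeq A$ that extends $f^*$. Now $\BC$ is the category of right $A$-modules, and $\Wh$ is the functor $-\otimes_AL$. Therefore \emph{a liftable isomorphism is induced by a normalized equivalence}.

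\alin{Signs and uniqueness}\label{signs}
The uniqueness in Theorem \ref{torelli} i) is part ii) of the next lemma.

\begin{lem}
i) Let $R=k$. An element of $\Picent(\BC)$ either fixes or exchanges the two irreducible representations above a general point of $D_i$. These signs give an injective homomorphism $\Picent(\BC)\to(\ZM/2\ZM)^{I^+}$.

ii) For either ring $R$, a normalized element $\Phi$ of $\Picent(\BC)$ is trivial.
\end{lem}
\begin{proof}
i) The element is given by an invertible $A$-bimodule $\IC$ on which the two actions of $Z$ agree. Since $A\otimes\KC$ is a matrix algebra, we may view $\IC$ as a fractional ideal of $A$. It is projective over $Z$, so $\IC=\bigcap\IC_\pG$.

At each $\pG$, multiplication by $\IC_\pG$ is an order-preserving bijection of the chain of $A_\pG$-lattices, hence a shift by some integer $m_\pG$. This integer determines $\IC_\pG$, because $A_\pG$ is the stabilizer of the chain. The period of the chain is $2$ at the $D_i$ and $1$ elsewhere. At $D_i$, the two simple modules are exchanged exactly when $m_\pG$ is odd, and this spreads out to general closed points. If all these $m_\pG$ are even, each $\IC_\pG$ is generated by a power of $\pG$. Since $Z$ is factorial, $\IC=gA$ for some $g\in\KC^\times$.

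ii) The functor $\Phi_k$ preserves genericity. By i), applied on each component of $X$, there is an isomorphism $\eta:\mathrm{Id}\to\Phi_k$. Let $R=\OC$. Multiplying $\eta$ by a unit of $Z_k$, we may assume that $\eta_\WC$ comes from an isomorphism $\WC\to\Phi\WC$.

For $P$ finitely generated and projective, $\Wh(\eta_P)$ is the map $g\mapsto\Phi(g)\circ\eta_\WC$. It takes $\Hom(\WC,P)$ onto $\Hom(\WC,\Phi P)$. By Lemma \ref{satur}, $\eta_P$ and its inverse are integral. So $\Phi$ is isomorphic to the identity on these objects, and hence on $\BC$.
\end{proof}

\subsection{Admissible isomorphisms in characteristic zero}\label{seciso}

In this subsection $R=k$, so that $X=T/W$. We view $T$ as the diagonal torus of $\prod_i\GL_{n_i}$. For a root $\alpha=x_{i,a}/x_{i,b}$ we put $q_\alpha=q_i$.

\alin{A volume form}\label{volume}
Let $\omega=\bigwedge d\log x_{i,a}$ and
$$\Omega=\omega^{\otimes2}\prod_\alpha\frac{\alpha-1}{\alpha-q_\alpha}
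=\pm\frac{(\bigwedge de_{i,j})^{\otimes2}}{\prod_i\big(e_{i,n_i}^2\prod_{a\neq b}(x_{i,a}-q_ix_{i,b})\big)}.$$
This is a rational bicanonical form on $X$ with divisor $-D$.

A divisorial valuation of a function field is a valuation $v=r\ord_E$, where $r\in\QM_{>0}$ and $E$ is a prime divisor on a normal model. For a rational $m$-canonical form $\eta$, put $a_v(\eta)=r(\ord_E\eta+m)$. This number is non-negative when $\eta$ is a wedge of logarithmic differentials. By the Hurwitz formula, it does not change when $v$ is extended to a finite extension field. The \emph{monomial} valuations of $k(T)$ are the $v_\lambda(\sum c_\mu x^\mu)=\min_{c_\mu\neq0}\langle\mu,\lambda\rangle$, for non-zero $\lambda\in X_*(T)_\QM$.

\begin{lem}
For every divisorial valuation $v$ of $k(X)$ we have $a_v(\Omega)\geq0$. Equality holds if and only if $v$ is the restriction of a monomial valuation.
\end{lem}
\begin{proof}
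Extend $v$ to a valuation $w=r\ord_E$ of $k(T)$. Choose a basis $y_1,\dots,y_d$ of $X^*(T)$ with $w(y_j)=0$ for $j\geq2$. The residue of $\omega$ along $E$ is $\pm\ord_E(y_1)\,d\log\bar y_2\wedge\dots\wedge d\log\bar y_d$. So $a_w(\omega)=0$ if and only if $w(y_1)\neq0$ and the $\bar y_j$ are algebraically independent, that is, if and only if $w$ is monomial.

Put $w^+=\max(w,0)$. If $w(\alpha)\neq0$ then $w(\alpha-q_\alpha)=w(\alpha-1)$. Therefore
$$a_v(\Omega)=2a_w(\omega)-\Sigma,\qquad\Sigma=\sum_\alpha\big(w^+(\alpha-q_\alpha)-w^+(\alpha-1)\big).$$
If $w$ is monomial then $\Sigma=0$. So it suffices to prove that $\Sigma\leq a_w(\omega)$ for every $w$.

Let $\delta(\alpha)=\max_{c\in k^\times}w^+(\alpha-c)$, and fix $s\geq0$. Declare two indices $a\neq b$ of the same factor equivalent if $\delta(x_a/x_b)>s$. This generates no further relations, because $k^\times\cdot\{g:w(g-1)>s\}$ is a group. On a class with $m$ elements there are constants $c_a$ such that $w(x_a/x_b-c_a/c_b)>s$. Let $m_c$ be the number of $a$ with $c_a=c$. The contribution of the class to
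$$\Sigma(s):=\#\{\alpha:w(\alpha-q_\alpha)>s\}-\#\{\alpha:w(\alpha-1)>s\}$$
is the integer
$$\sum_cm_{qc}m_c-\sum_cm_c(m_c-1)=m-\tfrac12\sum_c(m_{qc}-m_c)^2.$$
It is at most $m-1$, since $q$ is not a root of unity. Summing over the classes, $\Sigma(s)$ is at most the rank of $\{\alpha:\delta(\alpha)>s\}$.

Proceeding by decreasing values of $\delta$, choose independent roots $\alpha_1,\dots,\alpha_g$ with $\delta(\alpha_j)>0$ such that, for every $s$, those with $\delta(\alpha_j)>s$ span $\{\alpha:\delta(\alpha)>s\}$. Then $\Sigma=\int_0^\infty\Sigma(s)\,ds\leq\sum_j\delta(\alpha_j)$. Write $\delta(\alpha_j)=w(\alpha_j-c_j)$, and note that $w(\alpha_j)=0$. Completing the $\alpha_j$ to a basis of $X^*(T)_\QM$, we see that $\omega$ is a constant times $\prod_j\frac{\alpha_j-c_j}{\alpha_j}$ times a wedge of logarithmic differentials. Hence $a_w(\omega)\geq\sum_j\delta(\alpha_j)$.
\end{proof}

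\alin{The list of isomorphisms}\label{isok}
Put $s_i=(1+q_i)^2/q_i$. For a dominant weight $\mu$, let $m_\mu$ be its orbit sum and let $\Pi_\mu$ be the convex hull of $W\mu$. We write $\New(g)$ for the Newton polytope of a non-zero function $g$ on $T$.

\begin{pro}
Let $f:X\to X'$ be admissible. Then $f=\sigma\circ f_0$, where $\sigma:T\to T'$ is an isomorphism of based root data and $f_0^*e_{i,j}=c_{i,j}e_{i,j}$ with $c_{i,j}\in k^\times$. We have $\New(f^*m_\mu)=\Pi_{\sigma^*\mu}$. Identify $I^+$ and $I'^+$ through $\sigma$. Then for $i\in I^+$:
\begin{itemize}
\item if $n_i\geq3$, then $q_i=q_i'$;
\item if $n_i=2$, then $c_{i,2}/c_{i,1}^2=s_i/s_i'$;
\item if $q_i=q_i'$, then $c_{i,j}=c_{i,1}^j$ for all $j$.
\end{itemize}
Conversely, every map of this form is admissible.
\end{pro}
\begin{proof}
Comparing divisors gives $f^*\Omega'=u\Omega$, where $u$ is a unit, hence a constant times a character of $T$. By Lemma \ref{volume} for $X$ and $X'$, we have $v_\lambda(u)\geq0$ for all $\lambda$. So $u$ is constant. By the lemma again, $f$ matches the restrictions of the monomial valuations on the two sides. Therefore $f^*$ preserves the relation $\New(g)\subset\New(g')$ in both directions.

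Expanding in orbit sums shows that $\New(g)$ has the form $\Pi_\mu$ if and only if $g$ is not a sum of elements of $Z$ with strictly smaller polytopes. Hence $\New(f^*m_\mu)=\Pi_{\sigma^*\mu}$ for a bijection $\sigma^*$ between the sets of dominant weights. Newton polytopes add under products, so $\sigma^*$ is additive and extends to the lattices.

In type $A$, the inclusion $\Pi_\mu\subset\Pi_\nu$ holds exactly when $\nu-\mu$ is a sum of positive roots. So $\sigma^*$ preserves the monoid of such sums, and hence the simple roots. It preserves the dominant cone, so its transpose preserves the simple coroots, which are the primitive vectors on the edges of the dual cone. A simple root pairs positively with its own coroot only. Thus $\sigma$ is an isomorphism of based root data. The only lattice points of $\New(e_{i,j})$ are its vertices, so $f_0=\sigma^{-1}f$ has the stated form.

Fix $i\in I^+$ and drop it from the notation. An equation of $D_i$ is
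$$\Delta_s=\prod_{a<b}\big((x_a+x_b)^2-sx_ax_b\big).$$
Put $y_j=e_{j-1}e_{j+1}/e_j^2$ for $0<j<n$. The leading monomial of $y_j$ is $u_j=x_{j+1}/x_j$, so $\Delta_s/(e_1\cdots e_{n-1})^2$ is a polynomial in the $y_j$. With $u_0=u_n=0$, we have up to second order
$$e_j=x_1\cdots x_j(1+u_j+u_{j-1}u_j+u_ju_{j+1}),\qquad y_j=u_j(1+u_{j-1}-2u_j+u_{j+1}).$$
Comparing the coefficients of $u_j$ and of $u_1u_2$ gives
$$\frac{\Delta_s}{(e_1\cdots e_{n-1})^2}=1-s\sum_jy_j+(s-1)(s+2)y_1y_2+(\text{other monomials}),$$
where the term in $y_1y_2$ is present only for $n\geq3$.

The map $f_0^*$ multiplies $y_j$ by $\gamma_j=c_{j-1}c_{j+1}/c_j^2$, where $c_0=1$. It takes $\Delta_{s'}$ to a multiple of $\Delta_s$ by a unit, which is constant for reasons of degree. So $\gamma_j=s/s'$ for all $j$. If $n\geq3$, the function $(s-1)(s+2)/s^2$ must also take the same value at $s$ and $s'$. It is strictly decreasing for $s>4$, so $s=s'$ and $q=q'$. The three assertions follow, and the converse is clear.
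\end{proof}

Suppose that $q_i=q_i'$ for all $i\in I^+$. Then $f_0$ is a central translation. Also $\sigma$ extends to an isomorphism $\prod\GL_{n_i}\to\prod\GL_{n_i'}$, whose $i$-th component is a character times the standard representation of $\GL_{n_i}$ or its dual. So $f$ is induced by an isomorphism $T\to T'$ of the form
\begin{equation}\label{toric}
x'_{i,a}=u_i\,x_{i,a}^{\varepsilon_i}\quad(i\in I^+),\qquad x'_{j,1}=u_j\quad(n'_j=1).
\end{equation}
Here $\varepsilon_i=\pm1$, and each $u$ is a constant times a monomial in the $\det\rho_i(\Fr)$, $i\in I$.

\subsection{Lifting admissible isomorphisms}\label{seclift}

\alin{The exceptional maps}\label{rank2}
We first deal with the factors where $q_i$ can change.

\begin{lem}
Let $q,q'$ be prime powers prime to $\ell$. If $R=\OC$, assume that $v_\ell(q-1)=v_\ell(q'-1)$ and $v_\ell(q+1)=v_\ell(q'+1)$. Then there is a liftable isomorphism between the types $(2,q)$ and $(2,q')$ that preserves the main components.
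\end{lem}
\begin{proof}
Here $L=Z\oplus Z_T$, where $Z_T$ is attached to the composition $(1,1)$. Choose $r$ with $r^2=q'/q$ and put $c=r(1+q)/(1+q')$, so that $c^2=s/s'$.

Let $R=k$. Define $g:Z\to Z'$ by $g(e_1)=ce_1$ and $g(e_2)=e_2$. It takes $\Delta_s=e_1^2-se_2$ to $c^2\Delta_{s'}$. For any $\beta$ such that $\kappa:=r-(1+q')\beta$ is non-zero, define a $g$-semilinear bijection $\theta:Z_T\to Z_T'$ by
\begin{equation}\label{theta}
\theta(1)=1,\qquad\theta(x_2)=\kappa x_2+\beta e_1.
\end{equation}
Then $\theta(x_1-qx_2)=\kappa\frac{1+q}{1+q'}(x_1-q'x_2)$. The $Z$-module $Z_T^\circ$ is generated by $x_1-qx_2$ and $\Delta_s$. So $g\oplus\theta$ takes $L^\circ$ onto $L'^\circ$.

Now let $R=\OC$. Put $v_\pm=v_\ell(q\pm1)$ and $m=\ell^{v_-}$. We have $v_\ell(q-q')\geq v_-+v_+$. Indeed, for odd $\ell$ one of $v_\pm$ is $0$. For $\ell=2$ one of them is $1$, and two integers of equal valuation have a difference of larger valuation.

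It follows that $q$ and $q'$ have the same orbits of size at most $2$ on $\ell$-power roots of unity. So we may identify $X$ and $X'$. By (F1) and the Cayley--Hamilton theorem, $Z$ is generated by $\tr t$, $\det t$, $e_2^{\pm1}$, $\tr\Fr$ and $\tr(\Fr\,t)$. The last two vanish on irreducible representations. Thus $Z=Z'$. Also
$$Z_T=Z_T'=\OC[x_1^{\pm1},x_2^{\pm1},t_1,t_2]/(t_1^m-1,t_2^m-1).$$
Choose the sign of $r$ so that $v_\ell(r+1)\leq v_\ell(2)\leq v_+$. Then $r$ and $c$ are units congruent to $1$ modulo $m$.

Let $\epsilon$ be the characteristic function of the components where $t$ is scalar. These are the components that meet $D$. Define $g$ as above on each of them, and as the identity on the others. On reducible representations we have $m\epsilon=\sum_{j=0}^{m-1}(t_1/t_2)^j$. Writing $m\epsilon\,t_1^j=p_0+p_1t_1$, with $p_0,p_1$ symmetric polynomials in $t_1,t_2$, we get
$$m\epsilon\tr(\Fr\,t^j)=p_0\tr\Fr+p_1\tr(\Fr\,t)\in Z.$$
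The map $g$ multiplies $\tr(\Fr\,t^j)$ by $1+(c-1)\epsilon$ and fixes the other generators. So $g$ preserves $Z$, and so does $g^{-1}$.

It remains to find a $g$-semilinear automorphism of $Z_T$ that has the form \eqref{theta} on the support of $\epsilon$. If $m=1$, take $\beta=0$. If $m>1$, take $\beta=(r-1)/(q'-1)\in\OC$. Then $\kappa=1-2\beta$. The identity $\kappa(q'-1)=(r-1)^2+r^2(q-1)$ shows that $\kappa$ is a unit. Let $w$ exchange the indices $1$ and $2$, and put $\theta_0=1-\beta+\beta w$. This is a $Z$-linear automorphism of $Z_T$, with inverse $\kappa^{-1}(1-\beta-\beta w)$.

Let $\theta_1$ be the $g$-semilinear automorphism of $(Z_T)_k$ that fixes $1$ and $x_2$ on the support of $\epsilon$ and is the identity elsewhere. The ring $\epsilon Z_T$ has basis $1,x_2$ over $\epsilon\,\OC[t_1,e_1,e_2^{\pm1}]$. So $\theta_1^{\pm1}-1$ maps $Z_T$ into $m\epsilon Z_T\subset Z_T$. Then $\theta=\theta_0\theta_1$ is as required.
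\end{proof}

\alin{Reduction modulo $\ell$}\label{modl}
Let $R=\OC$, and let $\ch:X\to X_1$ send $(\rho_i)$ to the family of characteristic polynomials of $\Fr$. On $T_\psi$, the $i$-th polynomial is $\prod_{a\in\SC_i}(Y^{d_a}-z_a)$. Over $T_\psi$, each $\rho_i$ is realized by monomial matrices with entries in $\OC[T_\psi]$, and $t$ is diagonal and congruent to $1$ modulo the maximal ideal of $\OC$. By (F1), each $g\in Z$ therefore restricts to an element of $\OC[T_\psi]^{W_\psi}$, and
\begin{equation}\label{congr}
g|_{X_\psi}=\ch^*(g|_{X_1})\quad\text{in }\FM[T_\psi].
\end{equation}
The ring $\OC[T_\psi]^{W_\psi}$ is normal, and it is integral over $\ch^*\OC[T]^W$. So it is the integral closure of the image of $Z$ in $k[X_\psi]$. Admissible isomorphisms thus respect these integral models of the components. We denote reduction to $\FM$ by a bar.

\alin{Proof of Theorem \ref{torelli} i)}\label{prooflift}
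By \ref{liftable} and \ref{signs}, it remains to prove the following.

\begin{pro}
Every admissible isomorphism $f:X\to X'$ is liftable.
\end{pro}
\begin{proof}
If $R=k$, we compose $f$ with maps from Lemma \ref{rank2} to get $q_i=q_i'$ for $i\in I^+$. Then $f$ has the form \eqref{toric}, and we pass to Step 4. In Steps 1 to 3, $R=\OC$. Write $f_\psi:X_\psi\to X'_{\psi'}$ for the restrictions of $f$. Proposition \ref{isok} applies to each of them.

\emph{Step 1: the main components.} By Proposition \ref{isok}, the sum of the squares of the multiplicities of the labels is the same for $\psi$ and $\psi'$. This sum is maximal exactly when $t$ is scalar in each $\rho_i$. After multiplying the $\tilde\sigma'_i$ by characters, we may therefore assume $f(X_1)=X_1'$. We identify $I^+$ and $I'^+$ through $f_1$. The constants $c_{i,j}$ of $f_1$ are units, since $f_1$ respects the integral models. By \eqref{congr},
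\begin{equation}\label{square}
\overline{\ch}{}'\circ\bar f_\psi=\bar f_1\circ\overline\ch.
\end{equation}

\emph{Step 2: reduction to $q_i=q_i'$ for all $i\in I^+$.} Only the factors with $n_i=2$ need attention. For such a factor $s_i/s_i'$ is a unit, so $v_\ell(q_i+1)=v_\ell(q_i'+1)$.

Consider the components $X_\psi$ of maximal dimension, those with all $d_a=1$. Take an irreducible component of $D\cap X_\psi$ with label $(j,o)$. The reductions of its integral points are mapped by $\overline\ch$ onto the reduction $\bar D_j$ of $D_j$. The $\bar D_j$ are distinct, and $\bar f_1(\bar D_j)=\bar D_j'$. A component with $j=i$ exists if and only if $\rho_i(t)$ is scalar on $X_\psi$. By \eqref{square}, $f$ preserves this property. Among the components of maximal dimension, the proportion that have it is $2/(\ell^{v_\ell(q_i-1)}+1)$. Hence $v_\ell(q_i-1)=v_\ell(q_i'-1)$.

We may now compose with maps from Lemma \ref{rank2}, and assume $q_i=q_i'$ for all $i\in I^+$. Then $f_1$ has the form \eqref{toric}, with unit constants. We view the $u_i$ as units of $Z$ through $\ch$.

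\emph{Step 3: the other components.} We claim that there are bijections $\SC_i\simeq\SC_i'$, for $i\in I^+$, that preserve the $d_a$ and the relation of having the same label, and such that $f_\psi$ is induced by the isomorphism
\begin{equation}\label{monomial}
z'_a=c_a\,u_i^{d_a}z_a^{\varepsilon_i}\quad(a\in\SC_i,\ i\in I^+),\qquad z'_j=c_j\,u_j\quad(n_j'=1),
\end{equation}
where the constants $c$ depend only on the labels.

Let $(z_a)$ be the generic point of $\bar T_\psi$. Lift its image under $\bar f_\psi$ to a point $(z_b')$ of $\bar T'_{\psi'}$ over an algebraic closure of $\FM(\bar T_\psi)$. The $z'_b$ are algebraically independent over $\FM$. By \eqref{square}, the map $x\mapsto\bar u_ix^{\varepsilon_i}$ takes the roots of $\prod_{a\in\SC_i}(Y^{d_a}-z_a)$ to those of $\prod_{b\in\SC_i'}(Y^{d_b}-z_b')$, with multiplicities. On either side, two roots belong to the same factor if and only if their ratio lies in $\FM$. This gives bijections $\SC_i\simeq\SC_i'$ that preserve the $d_a$, and such that $z'_a=\bar u_i^{d_a}z_a^{\varepsilon_i}$. Likewise $z_j'=\bar u_j$ when $n'_j=1$.

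Let $\tau^*:X^*(T'_{\psi'})\to X^*(T_\psi)$ be the linear part of this monomial map. It is injective, since the $z'_b$ are independent. So $\New(\bar f_\psi^*m_\mu)=\tau^*\Pi_\mu$. On the other hand, let $\sigma_\psi$ be the isomorphism of root data attached to $f_\psi$. The coefficients of $f_\psi^*m_\mu$ at the vertices are units, since both $f_\psi$ and its inverse are integral. So this polytope is also $\sigma_\psi^*\Pi_\mu$.

Hence $\tau^*\mu\in\sigma_\psi^*(W'_{\psi'}\mu)$ for every weight $\mu$. A lattice is not a finite union of subgroups of smaller rank, so $\tau^*=\sigma_\psi^*w$ for a single $w\in W'_{\psi'}$. In particular $\tau^*$ is a bijection on roots. When $a,b\in\SC_i$ and $d_a=d_b$, it takes $z'_a/z'_b$ to $(z_a/z_b)^{\varepsilon_i}$. So our bijections preserve the relation of having the same label, and corresponding labels have the same parameter $q_i^{d_a}$. By Proposition \ref{isok}, $f_\psi$ is then induced by $\sigma_\psi$, or equally by $\tau$, composed with a central translation. This proves the claim.

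\emph{Step 4: the Levi subgroups.} Let $\bm$ be a family of compositions. Let $\bm'$ be obtained by reversing the $i$-th composition whenever $\varepsilon_i=-1$. In the description of $X_\bm$ by pairs $(z,h)$, apply \eqref{monomial} to $z$, and reverse $h$ on $\SC_i$ whenever $\varepsilon_i=-1$. This defines an isomorphism $f_\bm:X_\bm\to X'_{\bm'}$ above $f$. It takes $D_\bm$ to $D'_{\bm'}$, because inversion exchanges the roles of $a$ and $b$ in the equation $z_a=q_i^{d_a}z_b$. It remains to check that $f_\bm^*Z'_{\bm'}=Z_\bm$.

The torus $\Theta_\bm$ of families of unramified characters, one for each $\rho_{i,h}$, acts on $X_\bm$ and grades $k[X_\bm]$. It is the centre of a Levi subgroup of $\prod\GL_{n_i}$. The linear part of \eqref{toric} restricts to an isomorphism $\Theta_\bm\to\Theta_{\bm'}$. By \eqref{monomial}, $f_\bm$ is equivariant for this one isomorphism on all components. So $f_\bm^*$ respects the gradings.

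If $w\in\Gamma_i$ has non-zero degree, the homogeneous components of $\tr\wedge^j\rho_i(w)$ are the products $\prod_h\tr\wedge^{j_h}\rho_{i,h}(w)$ with $\sum j_h=j$. They include each $\tr\wedge^j\rho_{i,h}(w)$. By (F1), $Z_\bm$ is therefore the smallest graded $R$-subalgebra of $k[X_\bm]$ that contains the image of $Z$. Since $f^*Z'=Z$, we get $f_\bm^*Z'_{\bm'}=Z_\bm$. The sum of the $f_\bm^*$ is the required bijection $L'\to L$.
\end{proof}

\alin{Proof of Theorem \ref{classif}}
Blocks with the same invariants are equivalent by \ref{liftable} and Lemma \ref{rank2}. Indeed, for the type $(1,q)$ the ring $L=Z$ is $k[\ZM]$ or $\OC[\ZM\times\ZM/\ell^{v_\ell(q-1)}]$.

Conversely, suppose there is an admissible isomorphism. Proposition \ref{isok}, with Steps 1 and 2 above if $R=\OC$, matches the $n_i$, and it matches the invariants for $i\in I^+$. Let $R=\OC$, and apply Step 4 to the finest compositions. The degree zero part of $Z_\bm$ is then the group algebra of $B=\prod_i(\ZM/\ell^{v_\ell(q_i-1)})^{n_i}$. So $\FM[B]\simeq\FM[B']$. The $\ell^j$-th powers in $\FM[B]$ span a space of dimension $|\ell^jB|$, hence $B\simeq B'$. Cancelling the factors with $i\in I^+$ matches the remaining invariants.

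Finally, suppose that the derived categories are equivalent. By \cite{Rickard}, $A'$ is the endomorphism algebra of a tilting complex over $A$, the action of $Z$ on this complex gives an isomorphism $Z\simeq Z'$, and the complex remains tilting after flat base change on $Z$. Pass to the completed local ring of $X$ at a point $x$. The rank of the Grothendieck group of perfect complexes is then the number of irreducible representations above $x$. So the isomorphism $Z\simeq Z'$ is admissible. \qed

\subsection{Autoequivalences that are trivial on the centre}

We prove Theorem \ref{torelli} ii). By Theorem \ref{classif}, we may assume that $\BC$ is the principal block of $\prod_i\GL_{n_i}(F_i)$. Lemma \ref{signs}, applied to the main component, gives a homomorphism $\mathrm{sgn}:\Picent(\BC)\to(\ZM/2\ZM)^{I^+}$. We use two consequences of the classification of irreducible $\FM$-representations \cite[Ch.~V]{Vigsel}, \cite[\S\S6--9]{MS}. Both concern the principal block of $\GL_n(F)$.

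\smallskip
(F5) \emph{The representations induced from unramified characters of Levi subgroups span the Grothendieck group of finite length $\FM$-representations.}

\smallskip
(F6) \emph{If $\ell\nmid[n]_q!$, every irreducible $\FM$-representation has non-zero Iwahori invariants. If $\ell\mid[n]_q!$, the reduction of the Steinberg representation is reducible.}

\alin{The kernel of $\mathrm{sgn}$}\label{kernel}
Twists fix all simple objects, so they lie in the kernel. The module $\aG$ is recovered as $\Wh(\aG\otimes\WC)$, so $\Pic(Z)$ injects. By Lemma \ref{signs} it remains to treat an element $\Phi$ of the kernel when $R=\OC$.

By that lemma, $\Phi$ fixes the irreducible $k$-representations above $X_1$. It commutes with the reduction of lattices. The representations in (F5) lift to representations above $X_1$, so $\Phi$ fixes all irreducible $\FM$-representations. The genericity of an integral $k$-representation can be read off its reduction, and integral points are dense in $D$. So $\Phi_k$ has trivial signs on every component of $X$. Hence $\Phi$ fixes all simple objects of $\BC$.

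Let $\nG$ be a maximal ideal of $Z$. Since $\End(\WC)=Z$, the object $\WC$ has a simple quotient $S$ killed by $\nG$. It is also a quotient of $\Phi\WC$. By projectivity there are maps $\WC\to\Phi\WC$ and $\Phi\WC\to\WC$ that commute with the surjections onto $S$. Their two composites are elements of $Z\setminus\nG$. So $\WC$ and $\Phi\WC$ are locally isomorphic over $\mathrm{Spec}\,Z$. It follows that $\aG=\Hom(\WC,\Phi\WC)$ is invertible and that $\Phi\WC\simeq\aG\otimes\WC$. Then $\aG^{-1}\otimes\Phi$ is normalized, and it is trivial by Lemma \ref{signs}.

\alin{The image of $\mathrm{sgn}$}
Consider a single factor with $n\geq2$ and $[n]_q!\in R^\times$. All irreducible summands of the parameters then have dimension $1$. Together with (F6), this shows that every simple object has non-zero invariants under the pro-$p$ Iwahori subgroup. So the block is the category of modules over a direct factor of the pro-$p$ Iwahori--Hecke algebra, cut out by an idempotent of the finite torus.

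This algebra has an involution that fixes the finite torus and exchanges the trivial and sign characters \cite[Prop.~4.23]{VigHecke}. We get an autoequivalence $\Psi$ that takes the trivial $k$-representation to a generic one. Let $f$ be the automorphism of $X$ induced by $\Psi$. Then $\iota=\Phi_f^{-1}\Psi$ lies in $\Picent$ and takes the trivial representation to the Steinberg representation. By Lemma \ref{signs}, its sign is non-trivial. Applying this to one tensor factor at a time shows that the image of $\mathrm{sgn}$ contains $(\ZM/2\ZM)^J$. This settles the case $R=k$.

Let $R=\OC$, and suppose that $\Phi$ has non-trivial sign at $i$. Above $X_1$, the functor $\Phi_k$ is a product of the functors $\iota$ just constructed over $k$. So $\Phi$ takes the trivial $k$-representation to a tensor product whose $i$-th factor is the Steinberg representation. The trivial representation has irreducible reduction, so this tensor product has too. By (F6), $i\in J$. \qed

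\subsection{Langlands transfers}

\alin{The effect of $\Phi_f$ on parameters}\label{effect}
A unit $u$ on $X$ gives, at each point of $X$, an unramified character with value $u$ at $\Fr$. We write $(\rho,N)^{-1}$ for the dual of $(\rho,N)$.

\begin{lem}
Let $R=k$, and let $f$ be an admissible isomorphism of the form \eqref{toric}, with $q_i=q_i'$ for $i\in I^+$. Then $\Phi_f$ acts on $\PC$ by $(\rho_i',N_i')=u_i\otimes(\rho_i,N_i)^{\varepsilon_i}$ for $i\in I^+$, and by $\rho'_j=u_j$ if $n'_j=1$.
\end{lem}
\begin{proof}
Reverse the order of the $x'_{i,a}$ whenever $\varepsilon_i=-1$. Then \eqref{toric} respects simple roots, coroots and parameters. By Bernstein's presentation, it extends to an isomorphism of the Hecke algebras in (F4) that matches the standard generators.

On a simple module $\bigotimes\pi_i$, the central elements $u_i$ act by scalars. So the $i$-th factor of its pullback is obtained from $\pi_i$ by applying the pinned outer automorphism if $\varepsilon_i=-1$, and then multiplying by an unramified character. By the theorem of Gelfand and Kazhdan, the pinned automorphism takes $\pi_i$ to its contragredient. We thus have an equivalence that induces $f$ and acts on $\PC$ as stated. It preserves genericity, so it is $\Phi_f$ by Lemma \ref{signs} i).
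\end{proof}

\alin{Proof of Theorem \ref{criterion}}
Clearly (a) implies (b). By \ref{param}, $\xi$ restricts to a morphism $C'\rtimes\Gamma\to C\rtimes\Gamma$. Through Shapiro's lemma, it is given by representations $r_i:C'\rtimes\Gamma_i\to\GL_{n_i}$. The $i$-th component of the transfer of a parameter $\varphi'$ is $r_i\circ\varphi'|_{\Gamma_i}$. Let $f:X'\to X$ be the transfer of semisimple parameters. We assume (b) in the first three steps.

\emph{Step 1: $f$ is an isomorphism of varieties and $f(D')=D$.} The map $\xi_*$ commutes with the inclusion $X\subset\PC$ and with the projection $\PC\to X$. So $f$ is bijective, and $\xi_*$ is bijective on fibres. This gives $f(D')=D$.

Let $\varphi'\in X'_{\psi'}$ and let $S'$ be a maximal torus of its centralizer. Sending $s\in S'$ to the parameter $w\mapsto s^{\deg w}\varphi'(w)$ gives a map $S'\to T'_{\psi'}\to X'_{\psi'}$, which is a composite of two quotients by finite groups. The torus $\xi(S')$ lies in a maximal torus $S$ of the centralizer of $\xi\circ\varphi'$, and $f$ is covered by the homomorphism $S'\to S$. So $f$ is regular, and the image of each component is closed. Being bijective, $f$ maps each component bijectively onto a component. These are smooth, so $f$ is an isomorphism.

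\emph{Step 2: the derived groups.} Step 1 of \ref{prooflift} allows us to assume $f(X_1')=X_1$; that argument does not use integrality. By Proposition \ref{isok} we can identify $I'^+$ and $I^+$ so that $n_i=n_i'$ and $f(D_i')=D_i$.

Let $j\in I^+$, and take the parameter with monodromy $N'\neq0$ above a general point of $D_j'$. Then $N'$ lies in the Lie algebra of the factor $\SL_{n_j}^{\Gamma/\Gamma_j'}$ of $C'_{\rm der}$. It has a non-zero component in each simple factor, since $\Gamma$ permutes them transitively. By (b), the transfer has non-zero monodromy, and it lies above a general point of $D_j$. So $dr_i(N')\neq0$ if and only if $i=j$. The kernel of $dr_i$ is an ideal. Hence $r_i$ is trivial on $\SL_{n_j}^{\Gamma/\Gamma_j'}$ for $i\neq j$, and non-trivial for $i=j$.

A non-trivial $n$-dimensional representation of a power of $\SL_n$ is the standard representation of one factor, or its dual. That factor must be fixed by $\Gamma_i$. So after conjugation we have $\Gamma_i\subset\Gamma_i'$, and the first point of (c) holds.

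This point implies, by Schur's lemma, that the transfer has the form
\begin{equation}\label{transfer}
(\rho_i,N_i)=\chi_i\otimes(\rho_i',N_i')^{\varepsilon_i}|_{\Gamma_i}\quad(i\in I^+),\qquad\rho_j=\chi_j\quad(n_j=1),
\end{equation}
where each $\chi_i$ is the composite of $\varphi'$ with a character of $C'_{\rm ab}\rtimes\Gamma_i$. Consider the diagonalizable group
$$Y=H^1(\Gamma,C_{\rm ab})=\prod_i\Hom(\Gamma_i,k^\times)$$
and the surjection $\det:\PC\to Y$. Each $\chi_i$ depends only on $\det\varphi'\in Y'$, through a homomorphism followed by a translation. If $R=\OC$, the translation is by an integral character, because $\xi$ is bounded.

\emph{Step 3: the extensions $F_i|F_i'$.} Let $i\in I^+$. By (b) and \eqref{transfer}, restriction from $\Gamma_i'$ to $\Gamma_i$ is injective on semisimple representations of dimension $n_i$ with given determinant.

Suppose that $F_i|F_i'$ has residue degree $m>1$. Take a general unramified representation, and multiply two of its Frobenius eigenvalues by $\zeta$ and $\zeta^{-1}$, where $\zeta$ has order $m$. This changes the representation, but neither its determinant nor its restriction. So $F_i|F_i'$ is totally ramified, and we may take $\Fr$ in $\Gamma_i$.

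Suppose moreover that $F_i\neq F_i'$. Then $R=\OC$, and the inertia group of $\Gamma_i$ consists of $\ell$-th powers in that of $\Gamma'_i$. Let $e$ be the order of $q_i$ modulo $\ell$, and suppose $e\leq n_i$. Then there is a semisimple representation of $\Gamma_i'$ of dimension $n_i$ in which $t$ has order $\ell$ and determinant $1$. Indeed, take as the non-trivial eigenvalues of $t$ one orbit of size $e$ if $e>1$, and a pair $\zeta,\zeta^{-1}$ if $e=1$. The unramified representation with the same Frobenius has the same determinant and the same restriction, which is a contradiction. So $e>n_i$, which is the second point of (c).

\emph{Step 4: equivalence of (b) and (c).} Assume only the two points of (c). If $F_i\neq F_i'$, all semisimple representations of $\Gamma_i$ and $\Gamma_i'$ of dimension at most $n_i$ are unramified. So in all cases restriction is a bijection on Weil--Deligne representations of dimension at most $n_i$, and each element of $\Gamma_i'$ acts on all of them as some fixed element of $\Gamma_i$ does.

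By \eqref{transfer}, $\xi_*$ induces a map $f_{\rm ab}:Y'\to Y$, and it takes each fibre of $\det$ bijectively onto a fibre of $\det$. So $\xi_*$ is bijective if and only if $f_{\rm ab}$ is. Up to a translation, $f_{\rm ab}$ is the map on $H^1$ in (c). Together with Steps 2 and 3, this proves that (b) and (c) are equivalent.

\emph{Step 5: they imply (a).} Let $\Xi\subset Z^\times$ be the group generated by $R^\times$ and by the characters of $Y$, which are the products of functions $\det\rho_i(w)$. The map $f_{\rm ab}$ is an isomorphism of diagonalizable groups followed by a translation with values in $R^\times$. So $f^*\Xi=\Xi'$. The functions $\chi_i(w)$ also lie in $\Xi'$. By (F1), $Z$ is generated by $\Xi$ and by the $\tr\wedge^j\rho_i(w)$ with $i\in I^+$, and likewise for $Z'$. Formula \eqref{transfer} gives
$$f^*\tr\wedge^j\rho_i(w)=\chi_i(w)^j\tr\wedge^j\rho_i'(w^{\varepsilon_i}).$$
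With the first paragraph of Step 4, this shows that $f^*Z=Z'$. So $f$ is admissible, and Theorem \ref{torelli} provides a normalized equivalence $\Phi_f$.

On a component of $X'$, formula \eqref{transfer} treats the part of the parameter with label $(i,o)$ as follows. It dualizes it if $\varepsilon_i=-1$, renames the label, and multiplies the coordinates $z_a$ by the unit $\chi_i(\Fr)^{|o|}$. This is the map of Lemma \ref{effect} for the corresponding $k$-block. Hence $\Phi_f$ induces $\xi_*$.

Finally, two equivalences as in (a) differ by an autoequivalence that fixes all irreducible $k$-representations. Such an autoequivalence is trivial on $Z$ and has trivial signs, so it is a twist by \ref{kernel}. Conversely, twists fix all irreducible representations, and only the trivial twist is normalized. \qed

\end{document}
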